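\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\curl}{\mathrm{curl}}
\newcommand{\curlop}{\nabla\times}
\newcommand{\weakto}{\rightharpoonup}
\numberwithin{equation}{section}

\begin{document}
\title{Normalized solutions of arbitrary mass for nonlinear Maxwell and
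Schr\"odinger equations in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We look for pairs $(u,\la)$ solving
\[
\left\{
\begin{aligned}
&\curlop(\mu(x)^{-1}\curlop u)-\la\eps(x)u=\pa_uF(x,u)&&\text{in }\Om,\\
&\nu\times u=0&&\text{on }\pa\Om,\\
&\textstyle\int_\Om\langle\eps(x)u,u\rangle\,dx=\rho,
\end{aligned}
\right.
\]
where $\Om\subset\R^3$ is a bounded anisotropic medium and the mass $\rho>0$ is
given. We treat in parallel the Dirichlet problem for
$-\Delta u-\la u=\pa_uF(x,u)$ with $\int_\Om u^2\,dx=\rho$ on an arbitrary
bounded open set $\Om\subset\R^N$, $N\ge2$. The model nonlinearity is
$F=|u|^p/p$, with $p$ up to and including the Sobolev exponent. We prove that
\emph{every} mass is attained by infinitely many solutions. No symmetry of $\Om$
is needed. Below the Sobolev exponent, the number of solutions with
$0<\la\le\La$ is asymptotically at least the number of eigenvalues of the linear
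problem in $(0,\La]$.
\end{abstract}

{\bf MSC 2020:} Primary: 35Q60, 35Q55; Secondary: 35J20, 35B33, 58E05

{\bf Key words:} normalized solutions; time-harmonic Maxwell equations;
mass-supercritical nonlinearity; critical exponent; natural constraint; Morse index

\section{Introduction}\label{sec:intro}

Consider a nonlinear medium $\Om\subset\R^3$ with permeability tensor $\mu$ and
permittivity tensor $\eps$, enclosed by a perfect conductor. The profile
$u:\Om\to\R^3$ of an electric field oscillating with frequency $\omega$ satisfies
a curl-curl equation in which $\la=\omega^2$ is a parameter. We prescribe the size
of the field and regard the frequency as unknown:
\begin{equation}\tag{M}\label{eq:M}
\left\{
\begin{aligned}
&\curlop(\mu(x)^{-1}\curlop u)-\la\eps(x)u=f(x,u)\ \text{ in }\Om,\qquad
\nu\times u=0\ \text{ on }\pa\Om,\\
&\textstyle\int_\Om\langle\eps(x)u,u\rangle\,dx=\rho .
\end{aligned}
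\right.
\end{equation}
Here $f=\pa_uF$ and $\nu$ is the outer normal. A Kerr medium corresponds to
$F(x,u)=|\Gamma(x)u|^4$. The scalar counterpart of \eqref{eq:M} describes standing
waves of the nonlinear Schr\"odinger equation in $\Om\subset\R^N$:
\begin{equation}\tag{S}\label{eq:S}
-\Delta u-\la u=f(x,u)\ \text{ in }\Om,\qquad u\in H^1_0(\Om),\qquad
\int_\Om u^2\,dx=\rho .
\end{equation}
The number $\rho$ is called the mass, and solutions of \eqref{eq:M} or
\eqref{eq:S} are called normalized. The aim of this paper is to decide which
masses occur.

Let $f=|u|^{p-2}u$. Solutions of \eqref{eq:S} are critical points of the energy on
a sphere in $L^2(\Om)$. If $p<2+4/N$, the energy is bounded below on this sphere,
and Lusternik--Schnirelmann theory applies for every $\rho$. If $p>2+4/N$, or if
$p=2+4/N$ and $\rho$ is large, concentration drives the energy to $-\infty$ and
the classical minimax values are lost. The Kerr exponent in dimension three lies
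in this range. Problem \eqref{eq:M} has a second difficulty. The curl operator has
an infinite-dimensional kernel, so bounded sequences need not converge in $L^2$,
and a weak limit may have the wrong mass.

For \eqref{eq:S} with $p\ge2+4/N$, Noris, Tavares and Verzini \cite{NTV} showed
that positive solutions in a ball exist only for a bounded range of masses.
Pierotti and Verzini \cite{PV} proved that, in smooth domains and below the
Sobolev exponent, a bound on the Morse index forces a bound on the mass. They
obtained solutions in general domains for bounded ranges of $\rho$, and for all
$\rho$ in special domains such as rectangles. De Coster, Dovetta, Galant and Serra
\cite{DDGS} studied the masses of action ground states and their nodal analogues.
Galant and Weth \cite{GW} used Nehari--Pankov ground states in wide spectral gaps.
This yields arbitrary masses on compact graphs and for a biharmonic equation on
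the two-torus, and small masses in general domains. At the Sobolev exponent,
solutions of small mass were found by Pierotti, Verzini and Yu \cite{PVY}. Whether
every mass occurs in a general domain has, to our knowledge, remained open since
\cite{PV}.

For the Maxwell equation with \emph{fixed} $\la$ there is a well developed theory,
initiated in bounded domains by Bartsch and Mederski \cite{BM1,BM2}. We refer to
\cite{BM3} for a survey, to \cite{Mandel} for a dual method, and to
\cite{MS,LWWY} for critical growth. The results on normalized solutions that we
know of \cite{BMS,BS} concern the whole space and cylindrically symmetric fields,
for which the kernel of the curl plays no role.

We show that both problems are solvable for every $\rho>0$, including at the
Sobolev exponent, and we count solutions. The starting point is the idea of
\cite{BM2}. Since the functional is concave along the kernel of the curl, one
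maximizes in these directions and works on the resulting natural constraint $\cM$.
We apply this after replacing the mass constraint by a convex penalty which is
active only when the mass exceeds $\rho$. Such penalties were used by Esteban and
S\'er\'e \cite{ES} and by Buffoni, Esteban and S\'er\'e \cite{BES}. The reduction
gives compactness in $L^2$ and finite Morse indices.

The problem is then to exclude critical points of mass less than $\rho$. In
\cite{BES} this requires a restriction on the size of the nonlinearity. Here we
move to a high minimax level instead. The level associated with the first $k$
eigenfunctions is $O(\rho k^{2/N})$. By the Cwikel--Lieb--Rozenblum inequality, a
critical point below this level at which the penalty is inactive has Morse index
$o(k)$. Such points cannot account for a $k$-dimensional minimax class, so the
penalty must be active at about $k$ pairs of critical points. The comparison of
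Morse indices with semiclassical eigenvalue bounds is borrowed from the work of
Bahri and Lions \cite{BL} and Tanaka \cite{Tanaka} on perturbations from symmetry.
What is new is its use to fix the mass.

\section{Statement of results}\label{sec:results}

We write $|\cdot|_q$ for the norm of $L^q(\Om)$. For problem \eqref{eq:M} we put
$N=d=3$ and assume:
\begin{itemize}
\item[(L1)] $\Om\subset\R^3$ is a bounded Lipschitz domain. The matrices
$\mu,\eps\in L^\infty(\Om,\R^{3\times3})$ are symmetric and uniformly positive
definite.
\end{itemize}
Let $H_0(\curl;\Om)$ be the completion of $\cC_0^\infty(\Om,\R^3)$ in the norm
$(|u|_2^2+|\curlop u|_2^2)^{1/2}$. Set
\[
(u,z)_\eps:=\int_\Om\langle\eps(x)u,z\rangle\,dx,\qquad
|u|_\eps^2:=(u,u)_\eps,\qquad
\cW_2:=\{w\in H_0(\curl;\Om):\curlop w=0\},
\]
and
\[
\cV:=\{v\in H_0(\curl;\Om):(v,w)_\eps=0\text{ for all }w\in\cW_2\}.
\]
The second hypothesis on the linear part is:
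\begin{itemize}
\item[(L2)] $\cV$ is continuously embedded in $H^s(\Om,\R^3)$ for some $0<s\le1$.
\end{itemize}
This holds with $s=1$ if $\pa\Om$ is of class $\cC^2$ and $\eps$ is Lipschitz
\cite[Proposition~3.1]{BM2}. If $\eps$ is a constant scalar, it holds with $s=1$
in convex domains \cite{ABDG} and with $s=1/2$ in all Lipschitz domains
\cite{Costabel}.

For problem \eqref{eq:S}, $\Om$ is any nonempty bounded open subset of $\R^N$,
$N\ge2$. We put $d=1$, $\eps=1$, $\cV=H^1_0(\Om)$ and $\cW_2=\{0\}$. We take $s=1$
if $N\ge3$, and any $s\in(0,1)$ if $N=2$.

In both problems the exponent $p$ satisfies $2<p\le p_s:=2N/(N-2s)$. The
nonlinearity $F:\Om\times\R^d\to\R$ is subject to the following conditions, with
some constant $c>0$.
\begin{itemize}
\item[(F1)] $F$ is measurable in $x$, even and of class $\cC^2$ in $u$,
$F(x,0)=0$, and $|\pa_u^2F(x,u)|\le c(1+|u|^{p-2})$.
\item[(F2)] $0\le 2F(x,u)\le\langle f(x,u),u\rangle$ and
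$\langle f(x,u),u\rangle-2F(x,u)\ge c^{-1}|u|^p-c$.
\item[(F3)] In the case of \eqref{eq:M}, $F$ is convex in $u$.
\end{itemize}
They are satisfied by $F(x,u)=|\Gamma(x)u|^p$ with
$\Gamma,\Gamma^{-1}\in L^\infty(\Om,\R^{d\times d})$, and by finite sums of such
terms with exponents in $(2,p]$, one of which equals $p$.

Let $0<\ka_1\le\ka_2\le\dots$ be the positive eigenvalues of the linear problem
($f=0$), repeated according to multiplicity, and let
\[
\fn(\La):=\#\{k:\ka_k\le\La\}.
\]
Let $\fn_\rho(\La_1,\La_2)$ be the number, possibly infinite, of pairs $\pm u$ of
weak solutions of \eqref{eq:M}, respectively \eqref{eq:S}, with
$\La_1\le\la\le\La_2$. Finally put
\[
\alpha:=\frac{N(p-2)}{2sp}.
\]
Then $\alpha\le1$, with equality only for $p=p_s$. The hypotheses above are in
force throughout the paper.

\begin{Th}\label{thm:sub}
Let $2<p<p_s$. There is a constant $C$ such that
\begin{equation}\label{eq:count}
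\fn_\rho(\La_1,\La_2)\ \ge\ \fn(\La_2)-\fn\big((1+\theta)\La_1\big)
-C\theta^{-N/(2s)}(1+\rho\La_2)^\alpha
\end{equation}
for all $\rho>0$, $0<\La_1<\La_2$ and $0<\theta\le1$. In particular, for all
$\rho>0$ and $\La_1>0$,
\begin{equation}\label{eq:weyl}
\liminf_{\La\to\infty}\frac{\fn_\rho(\La_1,\La)}{\fn(\La)}\ge1 ,
\end{equation}
and for every $\rho>0$ there is a sequence of solutions of mass $\rho$ with
$\la\to\infty$.
\end{Th}

At the Sobolev exponent we lose the count, but not the existence of solutions.

\begin{Th}\label{thm:crit}
Let $N\ge3$, $s=1$ and $p=2N/(N-2)$. There is a constant $C$ such that
$\fn_\rho(\La_1,\La_2)\ge1$ whenever the right-hand side of \eqref{eq:count} is
positive. For every $\rho>0$ there is a sequence of solutions of mass $\rho$ with
$\la\to\infty$.
\end{Th}

For the model nonlinearities the two theorems give the following.

\begin{Cor}\label{cor:model}
a) Let $\Om\subset\R^N$ be bounded, open and nonempty. Let $2<p<\infty$ if $N=2$
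and $2<p\le 2N/(N-2)$ if $N\ge3$. Then \eqref{eq:S} with $f=|u|^{p-2}u$ has
infinitely many solutions for every $\rho>0$.

b) Assume (L1), let $\pa\Om$ be of class $\cC^2$ and let $\eps$ be Lipschitz. Then
\eqref{eq:M} with $F=|\Gamma(x)u|^p$, $2<p\le6$, has infinitely many solutions
with $\la>0$ for every $\rho>0$.
\end{Cor}

\begin{Rem}\rm
a) The frequencies can be located. Suppose that $s=1$ and that Weyl's law
$\fn(\La)\sim C_\Om\La^{N/2}$ holds, as it does for \eqref{eq:S} in every bounded
open set \cite{Rozenblum}. Take $0<\delta\le1$ and $\theta=\delta/2$ in
\eqref{eq:count}. It follows that there is a solution of mass $\rho$ with
$\la\in[\La,(1+\delta)\La]$ as soon as $\La\ge C_\delta(1+\rho^{(p-2)/2})$.

b) The solutions of \eqref{eq:M} have $\curlop u\neq0$; see Lemma~\ref{lem:unique}.

c) By the results of \cite{NTV,PV} quoted above, Corollary~\ref{cor:model}~a)
fails in general for positive solutions, and for solutions whose Morse index is
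bounded independently of $\rho$. We make no claim for nonlinearities which are not
odd, or for exponents above $p_s$.
\end{Rem}

\section{Preliminaries}\label{sec:prelim}

We treat both problems in one notation. Let
\[
\langle v,h\rangle_\cV:=\int_\Om\langle\mu(x)^{-1}\curlop v,\curlop h\rangle\,dx
\ \text{ for \eqref{eq:M}},\qquad
\langle v,h\rangle_\cV:=\int_\Om\langle\nabla v,\nabla h\rangle\,dx
\ \text{ for \eqref{eq:S}},
\]
and $\|v\|^2:=\langle v,v\rangle_\cV$. By (L2), $\cV$ is compactly embedded in
$L^2$, and the curl is injective on $\cV$. Hence $\|\cdot\|$ is an equivalent norm
on $\cV$. The space $\cV$ is embedded in $L^p$, compactly if $p<p_s$. It has an
orthogonal basis $(e_k)$ with $\langle e_k,h\rangle_\cV=\ka_k(e_k,h)_\eps$ for all
$h\in\cV$.

The space $\cW:=\cW_2\cap L^p$ is closed in $L^p$, and we set $X:=\cV\oplus\cW$.
For \eqref{eq:M} this is $H_0(\curl;\Om)\cap L^p$. We always write $u=v+w$ with
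$v\in\cV$ and $w\in\cW$, and similarly with indices. Thus
$|u|_\eps^2=|v|_\eps^2+|w|_\eps^2$. A pair $(u,\la)\in X\times\R$ is a weak
solution of the differential equation if
\begin{equation}\label{eq:weak}
\langle v,h\rangle_\cV=\la(u,h+z)_\eps+\int_\Om\langle f(x,u),h+z\rangle\,dx
\qquad\text{for all }h\in\cV,\ z\in\cW .
\end{equation}
The energy is
\[
J(u):=\frac12\|v\|^2-\int_\Om F(x,u)\,dx .
\]
Put $G(u):=\int_\Om\big(\frac12\langle f(x,u),u\rangle-F(x,u)\big)\,dx$. By (F2),
\begin{equation}\label{eq:G}
G(u)\ge0,\qquad |u|_p^p\le c\big(c|\Om|+2G(u)\big).
\end{equation}
Testing \eqref{eq:weak} with $u$ shows that every solution satisfies
\begin{equation}\label{eq:energy}
J(u)=\frac\la2|u|_\eps^2+G(u).
\end{equation}

We begin with two eigenvalue estimates.

\begin{Lem}\label{lem:lower}
There is $c_0>0$ such that $\fn(\La)\ge c_0\La^{N/2}$ for all large $\La$.
\end{Lem}

\begin{proof}
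Divide a cube contained in $\Om$ into $l^N$ equal cubes. In each of them place a
rescaled copy of a fixed nonzero test function, and let $Z$ be the span of these
copies. For \eqref{eq:S} we have $\|z\|^2\le Cl^2|z|_2^2$ on $Z$, so
$\ka_{l^N}\le Cl^2$.

For \eqref{eq:M} choose the test function to be the curl of a test function. Write
$z\in Z$ as $v+w$ with $v\in\cV$, $w\in\cW_2$. Then
$\int_\Om\langle z,w\rangle\,dx=0$, hence $|z|_2\le|v|_2$. So the map $z\mapsto v$
is injective, and
$\|v\|^2\le C|\curlop z|_2^2\le Cl^2|z|_2^2\le Cl^2|v|_\eps^2$. Again
$\ka_{l^N}\le Cl^2$.
\end{proof}

We use the Cwikel--Lieb--Rozenblum inequality in the following form
\cite{Cwikel,Frank}. If $0<s<N/2$ and $0\le W\in L^{N/(2s)}(\R^N)$, then every
subspace of $H^s(\R^N,\R^d)$ on which $\|h\|_{H^s}^2\le\int W|h|^2\,dx$ has
dimension at most $C\int W^{N/(2s)}dx$, where $C=C(N,s,d)$.

\begin{Lem}\label{lem:index}
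There is a constant $C$ with the following property. Let $\La_1>0$,
$0<\theta\le1$, $\La\le(1+\theta/3)\La_1$ and $u\in L^p(\Om,\R^d)$. If
$Z\subset\cV$ is a subspace such that
\begin{equation}\label{eq:neg}
\|h\|^2\le\La|h|_\eps^2+\int_\Om\pa_u^2F(x,u)[h,h]\,dx\qquad\text{for all }h\in Z,
\end{equation}
then
$\dim Z\le\fn((1+\theta)\La_1)+C\theta^{-N/(2s)}(1+|u|_p^p)^\alpha$.
\end{Lem}

\begin{proof}
Let $Z'$ consist of those $h\in Z$ which are orthogonal to all $e_k$ with
$\ka_k\le(1+\theta)\La_1$. The codimension of $Z'$ in $Z$ is at most
$\fn((1+\theta)\La_1)$. On $Z'$ we have
\[
\La|h|_\eps^2\le\frac{1+\theta/3}{1+\theta}\|h\|^2\le\Big(1-\frac\theta3\Big)\|h\|^2 .
\]
Hence $\frac\theta3\|h\|^2\le\int_\Om W|h|^2\,dx$ on $Z'$, where
$W:=c(1+|u|^{p-2})$ in $\Om$ and $W:=0$ elsewhere. There is a bounded linear
extension operator $\cV\to H^s(\R^N,\R^d)$. For \eqref{eq:M} this follows from
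(L1) and (L2), and for \eqref{eq:S} one extends by zero. Therefore
\[
\dim Z'\le C\theta^{-N/(2s)}\int_\Om\big(1+|u|^{\alpha p}\big)\,dx .
\]
Since $\alpha\le1$, H\"older's inequality completes the proof.
\end{proof}

The next two lemmas rest on convexity along $\cW$. If $\cW=\{0\}$ they do not
require (F3).

\begin{Lem}\label{lem:minty}
Let $\cW_{(j)}$ be an increasing sequence of subspaces of $\cW$ with dense union.
Let $u_j=v_j+w_j$ with $w_j\in\cW_{(j)}$, and suppose that $v_j\to v$ in $L^p$,
$w_j\weakto w$ in $L^p$, $\la_j\to\la>0$ and
\[
\la_j(u_j,z)_\eps+\int_\Om\langle f(x,u_j),z\rangle\,dx=0
\qquad\text{for all }z\in\cW_{(j)} .
\]
Then $u_j\to u:=v+w$ in $L^2$, $\int_\Om F(x,u_j)\,dx\to\int_\Om F(x,u)\,dx$, and
$f(\cdot,u_j)\weakto f(\cdot,u)$ in $L^{p'}$.
\end{Lem}

\begin{proof}
This is clear if $\cW=\{0\}$, so assume (F3). The fields
$D_j:=\la_j\eps u_j+f(\cdot,u_j)$ are bounded in $L^{p'}$. Choose
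$z_j\in\cW_{(j)}$ with $z_j\to w$ in $L^p$. Then
\[
\int_\Om\langle D_j,u-u_j\rangle\,dx
=\int_\Om\langle D_j,v-v_j+w-z_j\rangle\,dx\to0 .
\]
By convexity,
\[
\frac{\la_j}2|u|_\eps^2+\int_\Om F(x,u)\,dx\ \ge\
\frac{\la_j}2|u_j|_\eps^2+\int_\Om F(x,u_j)\,dx+o(1).
\]
Both $|\cdot|_\eps^2$ and $\int_\Om F(x,\cdot)\,dx$ are weakly lower
semicontinuous, so each of them converges. Thus $u_j\to u$ in $L^2$. Consequently
$f(\cdot,u_j)\to f(\cdot,u)$ in measure, and a bounded sequence in $L^{p'}$ which
converges in measure converges weakly.
\end{proof}

\begin{Lem}\label{lem:unique}
Let $(u,\la)$ and $(u',\la')$ solve \eqref{eq:weak}, with $v=v'$, $\la\ge\la'>0$
and $|u|_\eps\ge|u'|_\eps$. Then $u=u'$, and $\la=\la'$ unless $u=0$. In
particular, a solution with $\la>0$ and $u\ne0$ has $v\neq0$.
\end{Lem}

\begin{proof}
If $\cW=\{0\}$ then $u=u'$ trivially. Otherwise test both equations with
$u-u'\in\cW$ and subtract:
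\[
\la'|u-u'|_\eps^2+(\la-\la')(u,u-u')_\eps
+\int_\Om\langle f(x,u)-f(x,u'),u-u'\rangle\,dx=0 .
\]
All three terms are nonnegative, so $u=u'$. By \eqref{eq:energy}, $u\neq0$
determines $\la$. For the last assertion compare with the solution $(0,\la)$.
\end{proof}

\section{Critical point theory with prescribed mass}\label{sec:theory}

In this section we assume:
\begin{itemize}
\item[(A1)] $\cV$ is compactly embedded in $L^p$.
\end{itemize}
We allow $\cV$ to be replaced by the span of $e_1,\dots,e_l$ with $l\ge k$, both
as the space of solutions and as the space of test functions in \eqref{eq:weak}.
The identity \eqref{eq:energy} and Lemmas \ref{lem:minty} and \ref{lem:unique} are
not affected by this.

Fix $\rho>0$, an index $k$ and a number $0<\La<\ka_k$. Let $m\ge0$ be an integer
with the following property.
\begin{itemize}
\item[(A2)] If $u\in X$ and $|u|_p^p\le c(c|\Om|+\ka_k\rho)$, then every subspace
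$Z\subset\cV$ satisfying \eqref{eq:neg} has dimension at most $m$.
\end{itemize}
We consider the set
\[
\cS:=\Big\{(u,\la)\text{ solving \eqref{eq:weak}}:\
|u|_\eps^2=\rho,\ \ \la\ge\La,\ \ J(u)\le\tfrac12\ka_k\rho\Big\}.
\]
By \eqref{eq:energy} and \eqref{eq:G}, every element of $\cS$ has $\la\le\ka_k$.
The main result of this section is the following alternative.

\begin{Th}\label{thm:abstract}
Assume (A1) and (A2). Then $\cS$ contains an element with $\la=\La$, or it
contains at least $k-m$ pairs $(\pm u,\la)$.
\end{Th}

The topological input is a finite-dimensional statement. For $M=0$ it is a version
of the known lower bounds for Morse indices at symmetric minimax levels
\cite{BL,LS,Tanaka}. We need a form which also counts critical points.

\begin{Prop}\label{prop:finite}
Let $H$ be a finite-dimensional Euclidean space, and let $\Phi\in\cC^2(H)$ be an
even Morse function with $\Phi'(v)v<0$ for $\|v\|=R$, where $R>0$. Let
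$Y\subset H$ be a subspace of dimension $k$, and let $U_1,\dots,U_M\subset H$ be
open sets. Suppose that
\begin{itemize}
\item[(i)] for each $i$, no trajectory of $-\nabla\Phi$ meets both $U_i$ and $-U_i$;
\item[(ii)] every critical point outside $\bigcup_i(U_i\cup-U_i)$ with
$\Phi\le\sup_Y\Phi$ has Morse index at most $m$.
\end{itemize}
Then $k\le m+M$.
\end{Prop}

\begin{proof}
Let $\vp_\tau$ be the local flow of $-\nabla\Phi$. It is odd, and it crosses the
sphere $S_R=\{\|v\|=R\}$ transversally outwards. There are finitely many critical
points in $\{\|v\|\le R\}$. Let $\Sigma$ be the intersection of $S_R$ with the
unstable manifolds of those among them which have index at most $m$. Then $\Sigma$
is a countable union of $\cC^1$ manifolds of dimension at most $m-1$, and it is
empty if $m=0$.

There is a linear map $L:H\to\R^m$ with no zero on $\Sigma$. Indeed, the set of
pairs $(z,L)$ with $z\in\Sigma$ and $Lz=0$ is a countable union of $\cC^1$
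manifolds of dimension at most $(m-1)+m(\dim H-1)<m\dim H$. Its projection to the
space of linear maps therefore has measure zero.

For $T>0$ put
\[
O_T:=\{y\in Y:\ \|\vp_\tau(y)\|<R\text{ for }0\le\tau\le T\}.
\]
This is a bounded, open, symmetric neighbourhood of $0$ in $Y$. For $y$ in its
closure the trajectory stays in $\{\|v\|\le R\}$ up to time $T$. By transversality,
$\vp_T(y)\in S_R$ for $y\in\pa O_T$. Choose continuous functions $\chi_i\ge0$ with
$\{\chi_i>0\}=U_i$, and define
\[
g_i(y):=\int_0^T\big(\chi_i(\vp_\tau(y))-\chi_i(-\vp_\tau(y))\big)\,d\tau .
\]
Each $g_i$ is continuous and odd. By (i), $g_i(y)=0$ only if $\vp_\tau(y)$ avoids
$U_i\cup-U_i$ for $0\le\tau\le T$.

Suppose that $k>m+M$. By the Borsuk--Ulam theorem, the odd map
\[
(L\circ\vp_T,g_1,\dots,g_M):\pa O_T\to\R^{m+M}
\]
has a zero $y_T$. Let $z\in S_R$ be a limit point of $\vp_T(y_T)$ as $T\to\infty$.
Then $Lz=0$. By continuous dependence, the backward trajectory of $z$ exists for
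all times and stays in the compact set
\[
\{\|v\|\le R,\ \Phi(v)\le\textstyle\sup_Y\Phi\}\setminus\bigcup_i(U_i\cup-U_i).
\]
It converges to a critical point in this set, which has index at most $m$ by (ii).
Hence $z\in\Sigma$, contradicting the choice of $L$.
\end{proof}

We now construct the functions to which Proposition~\ref{prop:finite} will be
applied. Let $\cV_{(j)}$ be the span of $e_1,\dots,e_j$, or all of $\cV$ if
$j\ge\dim\cV$. Let $\cW_{(j)}$ be increasing finite-dimensional subspaces of $\cW$
with dense union. The penalty is the convex $\cC^2$ function
\[
P_j(t):=j\,(t-\rho)_+^3 .
\]
Since $tP_j'(t)-P_j(t)=j(t-\rho)_+^2(2t+\rho)$, we have
\begin{equation}\label{eq:penalty}
tP_j'(t)-P_j(t)\ge\max\{2P_j(t),\,\rho P_j'(t)\}.
\end{equation}
Let $Q_j$ be a quadratic form on $\cV_{(j)}$ with $0\le Q_j(v)\le\|v\|^2/j$, to be
chosen below. On $\cV_{(j)}\oplus\cW_{(j)}$ define the $\cC^2$ function
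\[
J_j(u):=J(u)+\frac12Q_j(v)-\frac\La2|u|_\eps^2-P_j(|u|_\eps^2).
\]
By (F3), $J_j''(u)[z,z]\le-\La|z|_\eps^2$ for $z\in\cW_{(j)}$. Following
\cite{BM2}, we introduce the natural constraint
\[
\cM_j:=\{u\in\cV_{(j)}\oplus\cW_{(j)}:\ J_j'(u)|_{\cW_{(j)}}=0\}.
\]
For each $v\in\cV_{(j)}$ there is exactly one point
$m_j(v)\in\cM_j\cap(v+\cW_{(j)})$, namely the maximizer of $J_j$ on
$v+\cW_{(j)}$. The map $m_j$ is odd and independent of $Q_j$. It is of class
$\cC^1$ by the implicit function theorem. Put
\[
\Phi_j:=J_j\circ m_j .
\]
Then $\Phi_j'(v)=J_j'(m_j(v))|_{\cV_{(j)}}$, so $\Phi_j$ is even and of class
$\cC^2$. Moreover $\Phi_j(v+\tau h)\ge J_j(m_j(v)+\tau h)$, with equality at
$\tau=0$. Hence
\begin{equation}\label{eq:hessian}
\Phi_j''(v)[h,h]\ge J_j''(m_j(v))[h,h]\qquad\text{for }v,h\in\cV_{(j)} .
\end{equation}

We choose $Q_j$ so that $\Phi_j$ is a Morse function. This is possible by Sard's
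theorem. Indeed, the $\cC^1$ map $(v,Q_j)\mapsto\Phi_j'(v)$ is a submersion where
$v\neq0$. So for almost every $Q_j$ all nonzero critical points are nondegenerate,
and the same is clearly true of the critical point $0$. The admissible forms $Q_j$
make up a set of positive measure.

For $u=m_j(v)$ and $t=|u|_\eps^2$ we have $\Phi_j'(v)v=J_j'(u)u$. This gives
\begin{equation}\label{eq:identity}
\Phi_j(v)-\frac12\Phi_j'(v)v=G(u)+tP_j'(t)-P_j(t)
\end{equation}
and $\Phi_j'(v)v\le2\|v\|^2-2tP_j'(t)$. Since $t\ge|v|_\eps^2$ and $\cV_{(j)}$ is
finite-dimensional, it follows that $\Phi_j'(v)v<0$ for $\|v\|$ large.

Let $Y$ be the span of $e_1,\dots,e_k$, and let $j\ge k$. For $v\in Y$ we have
$\|v\|^2\le\ka_k|v|_\eps^2\le\ka_kt$. Since $F\ge0$,
\begin{equation}\label{eq:level}
\sup_Y\Phi_j\le\max_{t\ge0}\Big(\frac{(1+1/j)\ka_k-\La}{2}\,t-P_j(t)\Big)
\ \longrightarrow\ b:=\frac{\ka_k-\La}{2}\,\rho\qquad\text{as }j\to\infty .
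\end{equation}

To describe the limits of almost critical points, let $\cK$ be the set of
solutions $(u,\la)$ of \eqref{eq:weak} with
\[
|u|_\eps^2\le\rho,\qquad\la\ge\La,\qquad(\la-\La)(\rho-|u|_\eps^2)=0,\qquad
I(u):=J(u)-\frac\La2|u|_\eps^2\le b .
\]
Thus $\cS$ consists of the elements of $\cK$ with $|u|_\eps^2=\rho$. All other
elements of $\cK$ have $\la=\La$.

\begin{Lem}\label{lem:PS}
Suppose that, along a sequence $j\to\infty$, the points $v_j\in\cV_{(j)}$ satisfy
$\limsup\Phi_j(v_j)\le b$ and $\|\nabla\Phi_j(v_j)\|\to0$. Then there is
$(u,\la)\in\cK$ such that, along a subsequence,
\[
v_j\to v\ \text{ in }\cV,\qquad m_j(v_j)\to u\ \text{ in }L^2,\qquad
\Phi_j(v_j)\to I(u).
\]
\end{Lem}

\begin{proof}
Put $u_j=m_j(v_j)$, $t_j=|u_j|_\eps^2$ and $\la_j=\La+2P_j'(t_j)$. By
\eqref{eq:identity}, \eqref{eq:G} and \eqref{eq:penalty},
\[
|u_j|_p^p+P_j(t_j)+P_j'(t_j)\le C(1+\|v_j\|).
\]
On the other hand,
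\[
\|v_j\|^2\le2\Phi_j(v_j)+\La t_j+2P_j(t_j)+2\int_\Om F(x,u_j)\,dx\le C(1+\|v_j\|).
\]
Hence $\|v_j\|$, $|u_j|_p$ and $\la_j$ are bounded. As $P_j'(t_j)$ is bounded, we
get $(t_j-\rho)_+\to0$ and $P_j(t_j)=\frac13(t_j-\rho)_+P_j'(t_j)\to0$.

By (A1) we may assume that $v_j\weakto v$ in $\cV$, $v_j\to v$ in $L^p$,
$w_j\weakto w$ in $L^p$ and $\la_j\to\la\ge\La$. Since $u_j\in\cM_j$,
Lemma~\ref{lem:minty} applies. It allows us to pass to the limit in
$J_j'(u_j)[h+z]$ for fixed $h\in\cV_{(i)}$ and $z\in\cW_{(i)}$. By density,
$(u,\la)$ solves \eqref{eq:weak}. Also $t_j\to|u|_\eps^2\le\rho$. If this
inequality is strict, then $\la_j=\La$ for large $j$. Finally,
\[
\|v_j\|^2=\la_j|v_j|_\eps^2+\int_\Om\langle f(x,u_j),v_j\rangle\,dx+o(1)
\ \to\ \la|v|_\eps^2+\int_\Om\langle f(x,u),v\rangle\,dx=\|v\|^2 .
\]
So $v_j\to v$ in $\cV$, and $\Phi_j(v_j)\to I(u)$. In particular $I(u)\le b$.
\end{proof}

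\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
We may assume that $\cS$ consists of finitely many pairs $(\pm u^i,\la^i)$,
$1\le i\le M$, and that all $\la^i>\La$. The case $M=0$ is allowed. We have to
show that $k\le m+M$.

\emph{Step 1. There is $\delta>0$ such that, for each $i$, we have
$2\delta<\|v^i\|$ and $(u^i,\la^i)$ is the only element of $\cK$ with
$\|v-v^i\|\le2\delta$.}

By Lemma~\ref{lem:unique}, the $\cV$-components of the elements of $\cS$ are
nonzero and distinct. So if the claim fails, there are an index $i$ and
$(u_n,\La)\in\cK$ with $v_n\to v^i$. By \eqref{eq:energy}, $G(u_n)=I(u_n)\le b$,
so $(u_n)$ is bounded in $L^p$. Lemma~\ref{lem:minty}, with all subspaces equal to
$\cW$, yields a solution $(u',\La)$ with $v'=v^i$ and $|u'|_\eps^2\le\rho$. Now
Lemma~\ref{lem:unique} gives $\la^i=\La$, a contradiction.

For $\eta>0$ define the open sets
\[
U_i:=\{v\in\cV_{(j)}:\ \|v-v^i\|<\delta,\ \ |\Phi_j(v)-I(u^i)|<\eta\}.
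\]

\emph{Step 2. There is $\eta>0$ such that condition (i) of
Proposition~\ref{prop:finite} holds for $\Phi_j$ and all large $j$.}

Suppose that a trajectory meets $U_i$ and $-U_i$. Between these two points we have
$|\Phi_j-I(u^i)|<\eta$, because $\Phi_j$ is even and decreases along the
trajectory. This arc crosses the shell $\delta\le\|v-v^i\|\le2\delta$. The
decrease of $\Phi_j$ along the arc is the integral of $\|\nabla\Phi_j\|$ with
respect to arc length, and it is less than $2\eta$. Hence the shell contains a
point with
\[
\|\nabla\Phi_j(v)\|\le2\eta/\delta,\qquad|\Phi_j(v)-I(u^i)|<\eta .
\]
If the claim were false, we would obtain such points for some $i$ and sequences
$\eta\to0$, $j\to\infty$. By Lemma~\ref{lem:PS} there would be an element of $\cK$
whose $\cV$-component lies in the shell. This contradicts Step~1. From now on
$\eta$ is fixed.

\emph{Step 3. Condition (ii) of Proposition~\ref{prop:finite} holds for all large
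$j$.}

Let $v$ be a critical point of $\Phi_j$ with $\Phi_j(v)\le\sup_Y\Phi_j$, and put
$u=m_j(v)$.

First suppose that $|u|_\eps^2>\rho$. By \eqref{eq:level} and Lemma~\ref{lem:PS},
any sequence of such points with $j\to\infty$ has a subsequence converging to some
$\pm v^i$, with values converging to $I(u^i)$. So for large $j$ all of them lie in
$\bigcup_i(U_i\cup-U_i)$. If $M=0$, there are no such points for large $j$.

Now suppose that $|u|_\eps^2\le\rho$. Then $P_j$, $P_j'$ and $P_j''$ vanish at
$|u|_\eps^2$. By \eqref{eq:identity} and \eqref{eq:level}, we have
$2G(u)=2\Phi_j(v)\le\ka_k\rho$ for large $j$. Thus $|u|_p^p\le c(c|\Om|+\ka_k\rho)$
by \eqref{eq:G}. Let $Z$ be a subspace on which $\Phi_j''(v)$ is negative
definite. By \eqref{eq:hessian} and $Q_j\ge0$, it satisfies \eqref{eq:neg}. So
(A2) shows that the Morse index of $v$ is at most $m$.

Proposition~\ref{prop:finite}, applied to $\Phi_j$ for one large $j$, gives
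$k\le m+M$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sub}}\label{sec:sub}

Let $\rho$, $\La_1$, $\La_2$ and $\theta$ be given, and put $k:=\fn(\La_2)$. We may
assume that the right-hand side of \eqref{eq:count} is positive. Then
$(1+\theta)\La_1<\ka_k\le\La_2$. By Lemma~\ref{lem:index}, for every
$\La\in[\La_1,(1+\theta/3)\La_1]$ condition (A2) holds with $m$ equal to the
integer part of
\begin{equation}\label{eq:m}
\fn\big((1+\theta)\La_1\big)+C\theta^{-N/(2s)}(1+\rho\La_2)^\alpha .
\end{equation}
Here $C$ depends only on $\Om$, $\mu$, $\eps$, $s$, $p$ and $c$, and we use this
constant in \eqref{eq:count}. Condition (A1) holds because $p<p_s$.

If $\fn_\rho(\La_1,\La_2)$ is infinite, there is nothing to prove. Otherwise choose
$\La\in[\La_1,(1+\theta/3)\La_1]$ such that no solution of mass $\rho$ has
$\la=\La$. Theorem~\ref{thm:abstract} then yields at least $k-m$ pairs of
solutions of mass $\rho$ with $\La<\la\le\ka_k$. This proves \eqref{eq:count}.

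Now fix $\rho$ and $\La_1$, and take $\theta=1$. Since $\alpha<1\le N/2$,
Lemma~\ref{lem:lower} shows that \eqref{eq:m} is $o(\fn(\La_2))$ as
$\La_2\to\infty$. This proves \eqref{eq:weyl}. As $\La_1$ is arbitrary, there are
solutions of mass $\rho$ with $\la$ arbitrarily large. \hfill$\Box$

\section{Proof of Theorem~\ref{thm:crit}}\label{sec:crit}

Now (A1) fails, and we cannot expect convergence in $L^p$. But convergence in
$L^2$ is enough to preserve both the equation and the mass. For \eqref{eq:M} it
follows from the next lemma, whose proof adapts the local argument of Mederski and
Szulkin \cite[Theorem~3.1]{MS}. We use the following result of Lions \cite{Lions}.
If $h_l\weakto0$ in $H^1(\R^3)$ and $|h_l|^6\,dx$ converges weakly$^*$ to a measure
$\sigma$, then $\sigma$ is concentrated on an at most countable set.

\begin{Lem}\label{lem:critical}
Consider \eqref{eq:M} with $s=1$ and $p=6$. Suppose that $v_l\weakto v$ in $\cV$,
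$w_l\weakto w$ in $\cW$ and $\la_l\to\la>0$. Suppose also that
$D_l:=\la_l\eps u_l+f(\cdot,u_l)$ satisfies $\int_\Om\langle D_l,z\rangle\,dx=0$
for all $z\in\cW$. Then $u_l\to u=v+w$ in $L^2$ along a subsequence.
\end{Lem}

\begin{proof}
Extend $v_l-v$ to $\R^3$ by a bounded extension operator. Passing to a
subsequence, we may assume that $|v_l-v|^6\,dx\weakto\sigma$ as measures and that
$|u_l-u|^2\weakto g\ge0$ in $L^3(\Om)$. It suffices to show that $g=0$.

Let $B\subset\Om$ be a ball, and let $\phi\in\cC_0^\infty(B)$ with $0\le\phi\le1$.
In $B$ we can write $w_l-w=\nabla\xi_l$ with $\int_B\xi_l\,dx=0$. Then
$\xi_l\weakto0$ in $W^{1,6}(B)$, so $\xi_l\to0$ in $L^6(B)$. We have
$\nabla(\phi\xi_l)\in\cW$, and $(D_l)$ is bounded in $L^{6/5}$. Hence
\[
\int_\Om\phi\langle D_l,w_l-w\rangle\,dx
=-\int_\Om\xi_l\langle D_l,\nabla\phi\rangle\,dx\to0 .
\]
The fields $\tilde D_l:=\la_l\eps u+f(\cdot,u)$ converge strongly in $L^{6/5}$, so
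$\int_\Om\phi\langle\tilde D_l,u_l-u\rangle\,dx\to0$. By (L1) and (F3) there is
$c_1>0$ such that, for large $l$,
\[
c_1\int_\Om\phi|u_l-u|^2\,dx
\le\int_\Om\phi\langle D_l-\tilde D_l,u_l-u\rangle\,dx
=\int_\Om\phi\langle D_l,v_l-v\rangle\,dx+o(1).
\]
H\"older's inequality now gives
\[
\int_\Om\phi g\,dx\le C\Big(\int\phi\,d\sigma\Big)^{1/6}.
\]
Let $K\subset B$ be a compact set containing no atom of $\sigma$, so that
$\sigma(K)=0$. Letting $\phi$ decrease to the indicator function of $K$, we obtain
$\int_Kg\,dx=0$. Such sets $K$ exhaust $B$ up to a Lebesgue null set. Hence $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $k=\fn(\La_2)$ and $\La=\La_1$, and define $m$ and $C$ as in \eqref{eq:m}.
Lemma~\ref{lem:index} is valid for $p=p_s$, so (A2) holds. Suppose that the
right-hand side of \eqref{eq:count} is positive. Then $k>m$ and $\La<\ka_k$.

For $l\ge k$ replace $\cV$ by the span of $e_1,\dots,e_l$, and keep the whole
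space $\cW$. Now (A1) holds trivially, and (A2) holds with the same $m$. In either
alternative of Theorem~\ref{thm:abstract} the set $\cS$ is nonempty. We obtain
$(u_l,\la_l)$ satisfying \eqref{eq:weak} for all $h$ in the span of
$e_1,\dots,e_l$ and all $z\in\cW$, with
\[
|u_l|_\eps^2=\rho,\qquad\La_1\le\la_l\le\La_2,\qquad J(u_l)\le\tfrac12\La_2\rho .
\]
By \eqref{eq:energy} and \eqref{eq:G}, $(u_l)$ is bounded in $L^p$. Therefore
$\|v_l\|^2=2J(u_l)+2\int_\Om F(x,u_l)\,dx$ is bounded as well. Along a subsequence,
$v_l\weakto v$ in $\cV$, $w_l\weakto w$ in $\cW$ and $\la_l\to\la\in[\La_1,\La_2]$.

We may assume that $u_l\to u=v+w$ in $L^2$. This follows from Rellich's theorem
for \eqref{eq:S} and from Lemma~\ref{lem:critical} for \eqref{eq:M}. Hence
$|u|_\eps^2=\rho$ and $f(\cdot,u_l)\weakto f(\cdot,u)$ in $L^{p'}$. So $(u,\la)$
satisfies \eqref{eq:weak} for $h=e_1,e_2,\dots$ and $z\in\cW$, and by density for
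all test functions. This proves that $\fn_\rho(\La_1,\La_2)\ge1$.

Finally, $\alpha=1<N/2$. By Lemma~\ref{lem:lower}, for any $\rho$ and $\La_1$ the
right-hand side of \eqref{eq:count} with $\theta=1$ is positive once $\La_2$ is
large. As $\La_1$ is arbitrary, there are solutions of mass $\rho$ with $\la$
arbitrarily large.
\end{proof}

Corollary~\ref{cor:model} follows from Theorems \ref{thm:sub} and \ref{thm:crit}.
For $N=2$ one chooses $s\in(1-2/p,1)$, and in part b) one has $s=1$ by
\cite[Proposition~3.1]{BM2}.

\end{document}
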